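\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\ep{\varepsilon}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\DeclareMathOperator{\dv}{div}

\title[Order intervals and the Fu\v c\'ik spectrum]{Order intervals, the Fu\v c\'ik spectrum along rays and multiplicity for asymmetric homogeneous equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Dirichlet problem for $-\Delta u=\lambda(A(u^+)^p-(u^-)^p)$ in an arbitrary smooth bounded domain of $\RR^N$, $N\ge3$, with $p\ge1$ subcritical. For every fixed, sufficiently large $A$ and every large $k$, we find $\lambda>0$ and a solution with exactly $k$ positive nodal domains. For $p=1$, it follows that every sufficiently steep ray meets the Fu\v c\'ik spectrum in an unbounded set. For $p>1$, we obtain infinitely many sign-changing solutions of a superlinear problem which is not a lower order perturbation of an odd one. The proof is a max-min argument inside an order interval.
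\end{abstract}

{\small{\bf Keywords:} Fu\v c\'ik spectrum, jumping nonlinearity, sub-supersolutions, multiplicity without symmetry, nodal domains.}

\section{Introduction}

This paper is concerned with the problem
\begin{equation}\label{main}
-\Delta u=\lambda\big(A(u^+)^p-(u^-)^p\big)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
where $u^\pm=\max\{\pm u,0\}$ and $\lambda,A>0$. We assume throughout that
\begin{itemize}
\item[$(H)$] $\Omega\subset\RR^N$ is a bounded domain of class $C^\infty$, $N\ge3$, and $1\le p<\frac{N+2}{N-2}$.
\end{itemize}
For $A=1$ the equation is odd. It has infinitely many eigenvalues if $p=1$, and infinitely many solutions if $p>1$ \cite{AR}. We ask whether this remains true for a fixed $A\neq1$.

When $p=1$ this is a question on the spectrum $\mathcal F(\Omega)$ introduced by Fu\v c\'ik \cite{Fu} and Dancer \cite{Da}, that is, the set of pairs $(\lambda_+,\lambda_-)$ for which $-\Delta u=\lambda_+u^+-\lambda_-u^-$ has a nontrivial solution in $H^1_0(\Omega)$. Does the ray $\{(A\lambda,\lambda):\lambda>0\}$ meet $\mathcal F(\Omega)$ infinitely many times? Equivalently, for $A>1$, does the Bellman operator $\min\{-\Delta u,-\Delta u/A\}$ have infinitely many eigenvalues? The answer is classical on intervals and balls. In a general domain one knows the first nontrivial curve \cite{FG} and the curves issuing from the diagonal \cite{GK,Sc}. The closest result is due to Molle and Passaseo \cite{MP1}. For each $k$ they construct a curve whose eigenfunctions have $k$ small peaks, by letting $\lambda_+\to\infty$ with $k$ fixed. This gives only finitely many points on a given ray. To our knowledge, the question was open in a general domain for every $A\ne1$.

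When $p>1$ we meet the long-standing question of whether oddness is needed for the existence of infinitely many solutions of a superlinear problem. Wang \cite{Wa} found three nontrivial solutions without symmetry. Infinitely many are known for lower order perturbations of odd problems \cite{BL} and in radial domains \cite{AC}; see \cite{MP2} for a different approach to the forced equation. The preprint \cite{LL} announces infinitely many solutions under an Ambrosetti--Rabinowitz condition. It leaves sign-changing solutions aside, and we do not use it.

We answer both questions for all large $A$. Our solutions consist of $k$ small positive peaks on an almost constant negative background. We minimize the energy with the positions of the peaks prescribed, and then maximize over the positions, as in \cite{CPS,AW,MP1}. Peaks on a negative background also appear in \cite{DY}. Here $A$ is fixed while $k\to\infty$, so no parameter tends to zero along the sequence of solutions. All estimates must therefore be independent of $k$.

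The idea we take from Boureanu, Noris and Terracini \cite{BNT} is to run the whole variational scheme inside an order interval, and to use \emph{strict} sub and supersolutions to show that this restriction creates no spurious critical points. In \cite{BNT} strictness yields the invariance of enlarged cones under a descending flow. Here it shows that the constrained minimizer does not touch the barriers. The interval is very thin away from $\partial\Omega$, and this is the source of the uniformity in $k$.

There is a further difficulty. For fixed peaks the background is unstable under long waves if $p>1$, and only marginally stable if $p=1$. We restore convexity by adding a truncated squared norm of the force acting on the configuration, in the spirit of exact augmented Lagrangians \cite{DG}. We then prove that the added term vanishes at the max-min point. The separation of the peaks adapts an argument of Lieb for Coulomb systems (see \cite{PS}).

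\section{Statement of the main results}

Let $U$ be a positive, radially decreasing solution of
\[
-\Delta U=(U-1)_+^p\ \text{ in }\RR^N,\qquad U\to0\ \text{ at infinity}.
\]
To obtain it, continue harmonically a positive radial Dirichlet solution of $-\Delta\psi=\psi^p$ in a ball, scale it so that it tends to $-1$, and add $1$. We set
\[
M=\int_{\RR^N}(U-1)_+^p\,dx,\qquad \sigma=2-\tfrac12(N-2)(p-1)\in(0,2].
\]

\begin{theorem}\label{th}
Assume $(H)$ and let $\vartheta>0$. There exist $A_0$ and $k_0$ with the following property. For every $A\ge A_0$ and every integer $k\ge k_0A^{(N-2)/2}$ there are $\lambda>0$ and a solution $u$ of \eqref{main} such that $\{u>0\}$ has exactly $k$ components, $\{u<0\}$ is connected, and
\[
\Big|\frac{|\Omega|\,\lambda^{N/2}A^{(N-2)/2}}{Mk}-1\Big|<\vartheta .
\]
\end{theorem}

We have two applications.

\begin{theorem}\label{fucik}
Let $\Omega\subset\RR^N$, $N\ge3$, be a smooth bounded domain. There is $A_0$ such that, for every $A\ge A_0$, the rays $\{(A\lambda,\lambda)\}$ and $\{(\lambda,A\lambda)\}$ meet $\mathcal F(\Omega)$ in unbounded sets.
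\end{theorem}

\begin{theorem}\label{super}
Assume $(H)$ with $p>1$. There is $A_0$ such that, for every $A\ge A_0$, the problem $-\Delta u=A(u^+)^p-(u^-)^p$, $u\in H^1_0(\Omega)$, has a sign-changing solution with exactly $n$ nodal domains for every sufficiently large $n$.
\end{theorem}

We do not treat moderate values of $A$, nor the case $N=2$.

Section \ref{prel} contains the barriers, and Section \ref{peak} the analysis of one peak. In Section \ref{min} we set up the max-min problem. In Section \ref{contact} we show that its constraints are inactive, and in Section \ref{end} we conclude.

\section{Preliminaries}\label{prel}

Write $A=1+\rho^{-2}$, $m=M\rho^{N-2}$ and $a=m^{1/N}$. Define $R$ by $|\Omega_R|=km$, where $\Omega_R=R\Omega$. If $\lambda=tR^2$ and $u(x)=-w(Rx)$, then \eqref{main} becomes
\begin{equation}\label{w}
-\Delta w=g(w)-t\rho^{-2}(w^-)^p\ \text{ in }\Omega_R,\qquad g(s)=t|s|^{p-1}s .
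\end{equation}
Let $G(s)=t|s|^{p+1}/(p+1)$. We denote by $J$ the energy of \eqref{w}, and by $J^0$ the same energy without the last term. We have to solve \eqref{w} with $t=1+o(1)$.

The symbol $o(1)$ always refers to $\rho\to0$ and $R\to\infty$, \emph{with no relation between $\rho$ and $R$}, and it is uniform in all other variables. Constants $c_0,C_0$ depend only on $N,p$. We shall fix a small $c=c(N,p)$, then small $\ep,\ep'$, then a large $\tau$. Constants $C$ may depend on these and on $\Omega$. We put
\[
r=ca,\qquad h=a^{1/2},\qquad\delta=a,\qquad\gamma=a^{7/4},\qquad\eta=a^2|\log a| ,
\]
and note that $\rho/r\to0$. Moreover $\|\cdot\|$ is the $H^1$ norm, $\Gamma(|x|)$ is the fundamental solution of $-\Delta$, and $d$ is the distance to $\partial\Omega_R$. At bounded distance from the boundary, $d$ is smooth and $\Delta d=O(1/R)$.

Let $W$ be the increasing solution of $-W''=W^p$ on $[0,L]$ with $W(0)=0$, $W(L)=1$ and $W'(L)=0$; this determines $L$. We extend $W$ by $1$ and set $D_j=\{d>L+j\ep\}$.

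\begin{lemma}\label{barriers}
For small $\ep$ there are $\ep',\ep_1\in(0,\ep)$ and nondecreasing functions $\alpha_0,\beta_0$, tending uniformly to $W$ as $\ep\to0$, with the following properties.
\begin{itemize}
\item[(i)] $\alpha_0=0$ near $0$, $\alpha_0=1$ on $[L+\ep,\infty)$, $\beta_0(0)>0$, and $\beta_0=1+2\ep$ on $[L,\infty)$.
\item[(ii)] If $|t-1|,|s-1|\le\ep'$ and $R$ is large, then $s\alpha_0<\beta_0$ and
\begin{align*}
-\Delta(s\alpha_0(d))&\le g(s\alpha_0(d))-\ep_1&&\text{where }\alpha_0(d)>0,\\
-\Delta\beta_0(d)&\ge g(\beta_0(d))+\ep_1&&\text{where }\beta_0(d)<1+2\ep .
\end{align*}
\end{itemize}
\end{lemma}
\begin{proof}
Take $\beta_0(x)=(1+2\ep)W((1+2\ep)^{p/2}(x+\ep))$. It solves $-\beta_0''=(1+2\ep)\beta_0^p$ until it becomes constant. For $\alpha_0$, solve $-\alpha_0''=\alpha_0^p-3\ep_1$ backwards from $\alpha_0(L+\ep)=1$, $\alpha_0'(L+\ep)=0$ up to the first zero, and extend by constants. For small $\ep_1$ this zero is close to $\ep$. The inequalities follow for small $\ep'$, because $\Delta d=O(1/R)$.
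\end{proof}

From now on $|t-1|\le\ep'$. Our order interval is
\begin{gather*}
\cK=\{v\in H^1_0(\Omega_R):\alpha\le v\le\beta\},\\
\alpha=(1-\eta)\alpha_0(d),\qquad\beta=\min\{1+\eta,\beta_0(d)\}.
\end{gather*}
Thus $|v-1|\le\eta$ in $D_1$ for $v\in\cK$. Define $L_\ep$ by $\beta_0(L_\ep)=1-2\ep$, and let $\cN=\{L_\ep-\ep<d\le L+2\ep\}$. As $\ep\to0$ we have $L_\ep\to L$. Hence we may assume $\alpha\ge1/2$ on $\cN$, and
\begin{equation}\label{band}
\int_{\cN}\varphi^2\le\omega(\ep)\|\varphi\|^2,\qquad\omega(\ep)\to0 .
\end{equation}

\begin{lemma}\label{layer}
There are $\tau_0,c_0>0$, depending only on $p$, such that for large $R$
\[
\int_{\Omega_R}\big(|\nabla\varphi|^2-pW(d)^{p-1}\varphi^2\big)+\tau_0\int_{\{d>L\}}\varphi^2\ge2c_0\|\varphi\|^2\qquad\forall\varphi\in H^1_0(\Omega_R).
\]
\end{lemma}
\begin{proof}
The function $W'$ solves the linearized equation and is positive on $[0,L)$. Testing it against the first Dirichlet eigenfunction of $-\partial^2-pW^{p-1}$ on $(0,L)$ shows that the first eigenvalue is positive. By compactness, for large $\tau_0$ the analogous inequality holds on $(0,L+1)$ for functions vanishing at $0$. We integrate it along the normals, where the Jacobian is $1+O(1/R)$. On $\{d>L+1\}$ it suffices that $\tau_0\ge p+1$.
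\end{proof}

We recall two scale invariant estimates. Their constants are uniform, since the domains $D_2/R$ converge smoothly to $\Omega$.

\begin{proposition}\label{facts}
There is $C_\Omega$ such that the following hold for large $R$.
\begin{itemize}
\item[(i)] If $f\in L^2(D_2)$ has zero mean, there is $Y\in H^1_0(D_2;\RR^N)$ with $\dv Y=f$ and $\|\nabla Y\|_2\le C_\Omega\|f\|_2$.
\item[(ii)] If $Y\in H^1_0(D_2;\RR^N)$ and $\Delta Y=\dv\mathbf F$, then $\|\nabla Y\|_3^3\le C_\Omega\|\mathbf F\|_\infty\|\nabla Y\|_2^2$.
\end{itemize}
\end{proposition}
Part (i) is Bogovski\u\i's theorem \cite{Bo}. For (ii), Campanato's global $BMO$ estimate \cite{Ca} bounds the sharp maximal function of $\nabla Y$ by $C\|\mathbf F\|_\infty$. Its $L^2$ norm is at most $C\|\nabla Y\|_2$. Since $\nabla Y$ has zero mean, the Fefferman--Stein inequality in $L^3(D_2)$ (see \cite{DRS}) gives the claim.

\section{The energy of a single peak}\label{peak}

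Let $B=B_r(0)$, and let $\mathcal O$ be the set of $v\in H^1(B)$ with $1/4<\inf v\le\sup v<4$. We write $z(v)$ for the mean of $v$ on $\partial B$, and $H_v$ for the harmonic extension of its trace. Let $w^0[v]$ solve $-\Delta w^0=g(w^0)$ in $B$ with the same trace as $v$. It is unique among functions bounded by $5$, and $w^0=H_v+O(r^2)$.

Put $U_z(y)=zU(\sqrt{tz^{p-1}}\,y)$. Then $-\Delta U_z=t(U_z-z)_+^p$, and the right hand side has mass $Mt^{1-N/2}z^{\sigma-1}$. Fix a radial mollifier $\kappa_1$ supported in $B_1$, and set $Z^0(y)=y\kappa_1(y)$ and $Z(x)=\rho^{-2}Z^0(x/\rho)$.

\begin{lemma}\label{local}
There is a $C^1$ map $(v,t)\mapsto(w[v],b[v])$ on $\mathcal O$, with $b\in\RR^N$, such that
\[
-\Delta w=g(w)-t\rho^{-2}(w^-)^p+b\cdot Z\ \text{ in }B,\qquad w=v\ \text{ on }\partial B,\qquad\int_BwZ=0 .
\]
With $z=z(v)$, we have $(H_v-w)(\rho y)=U_z(y)+o(1)$, uniformly and in $C^1_{loc}$. The functional $\cE(v)=J_B(w[v])-J^0_B(w^0[v])$ depends only on the trace of $v$, and it satisfies:
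\begin{itemize}
\item[(i)] $\cE'(v)$ is a measure on $\partial B$ with density $(t^{1-N/2}z^{\sigma-1}+o(1))\,m/|\partial B|$;
\item[(ii)] $|\cE''(v)[\varphi,\varphi]|\le C_0\big(mz(\varphi)^2+r^2\int_B|\nabla\varphi|^2\big)$;
\item[(iii)] the function $e(z)=\cE(z)/m$ equals $t^{1-N/2}z^\sigma/\sigma+o(1)$, and\\ $|\cE(v)-me(z(v))|\le C_0r^2\int_B|\nabla v|^2$;
\item[(iv)] $\cE_t(sv)=s^2\cE_{ts^{p-1}}(v)$ for $s$ near $1$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathcal V=pt(U_z-z)_+^{p-1}$, understood as $t1_{\{U_z>z\}}$ if $p=1$. The solutions of $-\Delta\psi=\mathcal V\psi$ which vanish at infinity are spanned by the derivatives $\partial_jU_z$ (cf.\ \cite{FW}). Indeed, the regular radial solution is $\partial_zU_z-1$, which tends to $-1$. The first spherical harmonics give $\partial_jU_z$, and the higher ones are excluded by Sturm comparison with $-U_z'>0$. Also, $\int Z^0\otimes\nabla U_z$ is a nonzero multiple of the identity. Hence the Fredholm operator
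\[
(\psi,b)\mapsto\Big(\psi-\Gamma*(\mathcal V\psi-b\cdot Z^0),\ \int\psi Z^0\Big)
\]
is injective, and so invertible.

We write $w=H_v-\psi$ and use the variable $y=x/\rho$. Let $\mathcal G$ be the Dirichlet Green operator of $B_{r/\rho}$. The problem reads
\[
\psi=\mathcal G\big[t(\psi-H_v)_+^p-b\cdot Z^0-\rho^2g(H_v-\psi)\big],\qquad\int(\psi-H_v)Z^0=0 .
\]
If $\|\psi-U_z\|_\infty<1/8$, the first term in the bracket is supported in a fixed ball $B_{K_0}$. On this ball $H_v=z+O(\rho/r)$, and $\mathcal G$ tends to the Newtonian potential. The operator $\rho^2\mathcal G$ has norm $O(r^2)$. Thus $(U_z,0)$ is a solution up to $o(1)$, and the linearization is uniformly invertible, both in $L^\infty$ and in $H^1_0$.

The contraction principle gives a locally unique solution $\psi=U_z+o(1)$, $b=o(1)$. The $C^1_{loc}$ convergence follows from elliptic estimates. For $p=1$ we use here that $\{|U_z-z|<s\}$ has small measure for small $s$. The zero set of $w$ is a regular hypersurface, so the dependence on $(v,t)$ is $C^1$ in this case too. Uniqueness gives (iv), and shows that $w$ is radial when $v$ is constant.

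We return to the variable $x$. With $\omega_v=t\rho^{-2}(w^-)^p$ we have
\begin{equation}\label{Eprime}
\cE'(v)[\varphi]=\int_B\big(\omega_v-b\cdot Z-g(w)+g(w^0)\big)H_\varphi .
\end{equation}
The first two terms are supported in $B_{K_0\rho}$, where the Poisson kernel equals $(1+o(1))/|\partial B|$. Moreover $|w-w^0|\le C_0(m|x|^{2-N}+r^2)$, so the other two terms contribute a density $o(m/r^{N-1})$. This proves (i).

For (ii), put $n_1=\sup_{B_{K_0\rho}}|H_\varphi|$ and $n_2=\|H_\varphi\|_{L^2(B)}$. Then
\begin{gather*}
n_1\le|z(\varphi)|+C_0\rho r^{-N/2}\|\nabla\varphi\|_2,\\
n_2^2\le C_0\big(r^Nz(\varphi)^2+r^2\|\nabla\varphi\|_2^2\big).
\end{gather*}
By the invertibility in $H^1_0$, the derivatives of $\psi$ and $b$ in the direction $\varphi$ satisfy
\[
\|\nabla\dot\psi\|_2+m^{1/2}|\dot b|\le C_0(m^{1/2}n_1+rn_2).
\]
Differentiating \eqref{Eprime} we get $|\cE''(v)[\varphi,\varphi]|\le C_0(mn_1^2+n_2^2)$, and (ii) follows.

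The convergence of $\psi$ and scaling give $e(z)=\mathrm{const}\cdot t^{1-N/2}z^\sigma+o(1)$, and (i) identifies the constant. Finally we expand $\cE$ at the constant $z(v)$. The linear term vanishes by radial symmetry, and (ii) bounds the remainder.
\end{proof}

\section{Minimal energy between ordered sub-supersolutions}\label{min}

Let $\mathcal X$ be the compact set of $X=(X_1,\dots,X_k)\in\Omega_R^k$ such that
\[
d(X_i)\ge L_\ep,\qquad|X_i-X_j|\ge4r\quad(i\ne j).
\]
It is nonempty if $c\le1/8$. Let $z_i$ and $\cE_i$ be the translates of $z$ and $\cE$ to $B_i=B_r(X_i)$, and let $\bar z=k^{-1}\sum z_i$. Only $o(k)$ of the balls are not contained in $D_1$, so $\bar z(v)=1+o(1)$ on $\cK$. The reduced energy is
\[
I(X,v)=J^0(v)+\sum_i\cE_i(v).
\]

We now introduce the force acting on $(X,v)$. Fix a smooth $\theta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. The map
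\[
\pi(x)=x-\sum_i\theta(|x-X_i|/r)(x-X_i)
\]
collapses each $B_i$ to its centre. With $\kappa=h^{-N}\kappa_1(\cdot/h)$, we define the stress and its local average by
\begin{gather*}
S(v)=\big(\tfrac12|\nabla v|^2-G(v)+G(1)\big)\mathrm{Id}-\nabla v\otimes\nabla v,\\
\Sigma(v)(y)=\int\kappa(\pi(x)-y)\,S(v)(x)\nabla\pi(x)\,dx\qquad(y\in D_2).
\end{gather*}
Given $Y\in H^1_0(D_2;\RR^N)$, let $V=\kappa*Y$ and $\xi=V\circ\pi$. The field $\xi$ is constant on each $B_i$, so a change of variables gives
\begin{equation}\label{force}
\frac d{ds}\Big|_{s=0}I\big(X+s\xi(X),\,v\circ(\mathrm{id}+s\xi)^{-1}\big)=\int S(v):\nabla\xi=\int_{D_2}\Sigma(v):\nabla Y .
\end{equation}
We also need the field $\mathbb I(y)=\int\kappa(\pi(x)-y)\nabla\pi(x)\,dx$. Since $\nabla\pi-\mathrm{Id}$ has zero mean on each $B_{2r}(X_i)$, and $\int\dv\xi=0$, we have
\begin{equation}\label{Ipi}
\mathbb I=\mathrm{Id}+O(r/h),\qquad\int_{D_2}\mathbb I:\nabla Y=0 .
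\end{equation}

For matrices $\Xi$, put $\Theta_\delta(\Xi)=\theta(|\Xi|/\delta)\Xi$ and $\zeta(\Xi)=1-\theta(2|\Xi|/\delta)$. Let $K=\sup|\Theta_1'-\mathrm{Id}|^2$, and define
\begin{gather*}
\ell(\Sigma,\Xi)=\Sigma:\Theta_\delta(\Xi)+K\tau\zeta(\Xi)|\Sigma|^2-\frac{|\Xi|^2}{2\tau},\\
\Pi(\Sigma)=\max_{Y\in H^1_0(D_2;\RR^N)}\int_{D_2}\ell(\Theta_\gamma(\Sigma),\nabla Y).
\end{gather*}
Without the truncations, $\Pi$ would be $\frac\tau2\|\dv\Sigma\|_{H^{-1}}^2$. Since $\gamma/\delta\to0$, for $|\Sigma|\le2\gamma$ the function $\ell$ is uniformly concave in $\Xi$, and
\begin{equation}\label{ell}
\begin{gathered}
|\ell_\Sigma|\le C\min\{\delta,|\Xi|\},\qquad|\ell_\Sigma-\Xi|\le C|\Xi|^2/\delta,\\
|\ell|+|\ell_\Xi||\Xi|\le C(\gamma|\Xi|+|\Xi|^2).
\end{gathered}
\end{equation}
So the maximizer $Y$ is unique, and $\Pi$ may be differentiated with $Y$ frozen. In particular, $\Pi$ is $C\delta$-Lipschitz in $L^1(D_2)$. The equation for $Y$ is
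\begin{equation}\label{Y}
\Delta Y=\tau\dv\mathbf F,\qquad|\mathbf F|\le C\gamma,\qquad\mathbf F=\Theta_\gamma(\Sigma)\ \text{ where }|\nabla Y|\le\delta/2 .
\end{equation}
Hence $\|\nabla Y\|_2^2\le C\gamma^2|\Omega_R|$ and $0\le\Pi\le C\gamma^2|\Omega_R|$. We shall work with
\begin{gather*}
\widehat I(X,v)=I(X,v)+\Pi(\Sigma(v))+\tau km(\bar z(v)-1)^2,\\
\Phi(X,t)=\min_{v\in\cK}\widehat I(X,v).
\end{gather*}
Let $\cK^*$ be the convex set of $v\in\cK$ such that $\int_{B_a(y)}|\nabla v|^2\le a^{N+15/8}$ for all $y\in D_{3/2}$. For $v\in\cK^*$, the means of $|S(v)|$ on these balls are $o(\gamma)$. Then $\Sigma(v)=o(\gamma)$, and the truncation $\Theta_\gamma$ is inactive.

\begin{lemma}\label{EL}
The minimum is attained. Every minimizer $v$ is continuous, positive in $\Omega_R$, and belongs to $\cK^*$. It solves
\begin{equation}\label{eq}
\cL v:=-\dv(\mathcal A\nabla v)=F+\Lambda^--\Lambda^+,\qquad F=(1+O(\delta))g(v)-\sum_i\nu_i .
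\end{equation}
Here $\mathcal A=\mathrm{Id}+O(\delta)$ is symmetric, and both terms $O(\delta)$ are supported in $D_1$. Each $\nu_i$ is a measure on $\partial B_i$ with a density as in Lemma \ref{local}(i). The measures $\Lambda^-,\Lambda^+\ge0$ are carried by $\{v=\alpha>0\}$ and $\{v=1+\eta\}$ respectively. Moreover $v<\beta$ where $\beta<1+\eta$, and
\begin{equation}\label{LS}
\min\{F,0\}\le\cL v\le C .
\end{equation}
\end{lemma}
\begin{proof}
If $v_n\rightharpoonup v$ in $\cK$, then $\cE_i(v_n)\to\cE_i(v)$ by Lemma \ref{local}(i). Up to a quantity tending to zero, $\Pi$ changes by at most $C\delta\|\nabla(v_n-v)\|_2^2$, which is absorbed by the Dirichlet integral. So $\widehat I$ is weakly lower semicontinuous, and a minimizer exists.

The derivative of $\Pi(\Sigma(v))$ has the form $\int S'(v)[\varphi]:E$, where $|E|\le C\delta$ and $E$ is supported in $D_1$. The last term of $\widehat I$ adds a uniform measure of mass $o(m)$ on each $\partial B_i$. Hence $v$ solves the double obstacle problem for $\cL$ with datum $F$. The Lewy--Stampacchia inequality (see \cite{Ro}) states that
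\[
\min\{F,\cL\beta\}\le\cL v\le\max\{F,\cL\alpha\}.
\]
The obstacles are constant in $D_1$, so $\cL\beta=-\Delta\beta\ge0$ and $\cL\alpha=-\Delta\alpha\le C$. This gives \eqref{LS}. Then $v$ is H\"older continuous by the De Giorgi--Nash theorem, and \eqref{eq} holds with $\Lambda^\pm$ carried by the contact sets.

Suppose that $v=\beta<1+\eta$ at some point. Nearby we have $-\Delta v\le g(\beta)$, so $\beta-v\ge0$ is strictly superharmonic by Lemma \ref{barriers}. This is impossible. It follows that $v\ge0$ is superharmonic in $\{d<L_\ep-\ep\}$, and therefore $v>0$.

Finally, we test the variational inequality with $\chi^2(1-v)$, where $\chi$ is a cutoff between $B_a(y)$ and $B_{2a}(y)\subset D_1$. We get $\int_{B_a(y)}|\nabla v|^2\le C(\eta^2a^{N-2}+\eta a^N)$, so $v\in\cK^*$.
\end{proof}

\begin{lemma}\label{convex}
Given $c$, one can choose $\ep$ and $\tau$ so that, for $v,v+\varphi\in\cK^*$,
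\[
\widehat I(X,v+\varphi)\ge\widehat I(X,v)+\partial_v\widehat I(X,v)[\varphi]+\tfrac12Q(\varphi)-o(1)\|\varphi\|^2 .
\]
Here $Q(\varphi)=\int(|\nabla\varphi|^2+q\varphi^2)\ge c_0\|\varphi\|^2$, for a function $q$ with $|q|\le C$. In particular, the minimizer is unique.
\end{lemma}
\begin{proof}
We first consider $\Pi$, at a point $v$ of the segment. Let $\dot\Sigma=\Sigma'(v)[\varphi]$. The terms of $\dot\Sigma$ containing $\nabla v$ are $o(1)\|\varphi\|$ in $L^2$, because $v\in\cK^*$. By \eqref{Ipi}, and since $h\to0$ and $g(v)=t+O(\eta)$ in $D_1$,
\[
\|\dot\Sigma+t\varphi\,\mathrm{Id}\|_{L^2(D_2)}\le o(1)\|\varphi\| .
\]
The second derivative of $\ell$ in a direction $(\dot\Sigma,\dot\Xi)$ is at least
\[
2\dot\Sigma:\dot\Xi-3|\dot\Xi|^2/\tau-o(1)|\dot\Sigma|^2 .
\]
Indeed, $\Theta_\delta'\ne\mathrm{Id}$ only where $\zeta=1$, and there the error is absorbed by $2K\tau|\dot\Sigma|^2+|\dot\Xi|^2/\tau$. The terms containing $\Sigma$ carry a factor $\gamma/\delta$.

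Let $\bar\varphi$ be the mean of $\varphi$ on $D_2$, and let $\tau'=\tau/(6C_\Omega^2)$. Proposition \ref{facts}(i) provides $\dot Y$ with $\dv\dot Y=-\tau'(\varphi-\bar\varphi)$. We use $Y+s\dot Y$ as a competitor for $\Pi(\Sigma(v+s\varphi))$. The term $\int\ell_\Sigma:\Sigma''(v)[\varphi,\varphi]$ is $O(\delta)\|\varphi\|^2$. Thus $s\mapsto\Pi(\Sigma(v+s\varphi))$ is touched from below at $s=0$ by a function whose second derivative is at least
\[
\tau'\int_{D_2}(\varphi-\bar\varphi)^2-o(1)\|\varphi\|^2 .
\]
This holds at every point of the segment, so it is a lower bound for the second derivative in the sense of distributions.

Next, the trace inequality on the disjoint balls $B_i$ gives
\[
m\sum_iz_i(\varphi)^2\le C_1\int_{D_2\cup\cN}\varphi^2+o(1)\|\nabla\varphi\|_2^2,\qquad C_1=C_0c^{-N}.
\]
We apply this also to $\varphi-\bar\varphi$. Using $|\cN|=o(|D_2|)$ and $|D_2|\le km$, we find $C_2=C_2(c)$ such that
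\[
\int_{D_2}\varphi^2\le3km\,\bar z(\varphi)^2+C_2\int_{D_2}(\varphi-\bar\varphi)^2+C_2\int_{\cN}\varphi^2+o(1)\|\nabla\varphi\|_2^2 .
\]
Let $C_3=\tau_0+C_0C_1$, and choose $\tau$ with $2\tau\ge3C_3$ and $\tau'\ge C_2C_3$. By Lemma \ref{local}(ii), the second derivative of $\widehat I$ is at least $Q(\varphi)-o(1)\|\varphi\|^2$, with
\[
q=-g'(\beta_0(d))+\tau_01_{D_2}-(C_0C_1+C_2C_3)1_{\cN}.
\]
By Lemma \ref{layer} and \eqref{band}, we have $Q\ge c_0\|\cdot\|^2$ if $\ep$ is small in terms of $c$.
\end{proof}

We can now choose the configuration and the parameter $t$.

\begin{lemma}\label{choice}
There exist $X\in\mathcal X$ and $t=1+o(1)$ such that $X$ maximizes $\Phi(\cdot,t)$ and
\begin{equation}\label{tcond}
2\Phi(X,t)+(p-1)t\,\partial_t\Phi(X,t)=0 .
\end{equation}
\end{lemma}
\begin{proof}
As an infimum of continuous functions, $\Phi$ is upper semicontinuous. By Lemma \ref{convex} the minimizer depends continuously on $t$ in $H^1$. Hence $\Phi$ is differentiable in $t$, with $\partial_t\Phi=\partial_t\widehat I$. For fixed $\rho$ and $R$, this derivative is bounded uniformly in $X$.

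We test with $v=\alpha_0(d)$ for an upper bound, and drop the nonnegative terms for a lower bound. Lemma \ref{local} gives, uniformly in $X$ and $t$,
\[
\frac{\Phi(X,t)}{|\Omega_R|}=\phi(t)+o(1),\qquad\phi(t)=\frac{t^{1-N/2}}\sigma-\frac t{p+1}.
\]
If $p=1$, then $\phi$ changes sign only at $t=1$, and we take a zero of the continuous function $\max_X\Phi(X,\cdot)$. If $p>1$, then $t^{2/(p-1)}\phi(t)$ has a strict maximum at $t=1$, and we maximize $t^{2/(p-1)}\Phi(X,t)$ in both variables.
\end{proof}

\section{The constraints are inactive}\label{contact}

In this section and the next, $(X,t)$ is given by Lemma \ref{choice}. We denote by $v$ the minimizer and by $Y$ the maximizer for $\Pi(\Sigma(v))$. We put $z_i=z_i(v)$ and $\mu=\max v\in[1-\eta,1+\eta]$.

\begin{lemma}\label{balance}
We have
\begin{equation}\label{bal}
2\tau km(\bar z-1)=\int v\,d\Lambda^--\int v\,d\Lambda^++\mathcal R,
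\end{equation}
where $\mathcal R=o(\eta)km$, and $\mathcal R=0$ if $Y=0$. In particular, $\mu>1-\eta/2$.
\end{lemma}
\begin{proof}
By Lemma \ref{local}(iv), $\partial_vI[v]=2I+(p-1)t\partial_tI$. Testing \eqref{eq} with $v$ and using \eqref{tcond}, we obtain \eqref{bal} with
\[
\mathcal R=2\Pi+(p-1)t\,\partial_t\Pi-\int_{D_2}\ell_\Sigma:\Sigma'(v)[v].
\]
Now $\partial_t\Sigma=O(\eta)$ and $\Sigma'(v)[v]=-t\mathbb I+O(\gamma)$. By \eqref{Ipi} and \eqref{ell},
\[
|\mathcal R|\le C\big(\gamma\|\nabla Y\|_1+\|\nabla Y\|_2^2/\delta\big)\le C\gamma^2\delta^{-1}km=o(\eta)km .
\]
If $\mu\le1-\eta/2$, then $\Lambda^+=0$ and $\bar z\le1-\eta/2$, which contradicts \eqref{bal}.
\end{proof}

We need two local estimates. Let $d(x)\ge L_\ep$. By \eqref{LS}, in $B_{4a}(x)$ the function $\mu-v\ge0$ is the sum of an $\cL$-harmonic function and of a potential of size $Ca^2$ and energy $Ca^{N+2}$. Set $\iota=\min_{\overline B_{2a}(x)}(\mu-v)$. The inequalities of Harnack and Caccioppoli give
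\begin{equation}\label{har}
\sup_{B_{2a}(x)}(\mu-v)\le C_0\iota+Ca^2,\qquad\int_{B_r(x)}|\nabla v|^2\le C_0r^{N-2}\iota^2+Ca^{N+2}.
\end{equation}

Suppose in addition that $\iota\le Ca^2$. Then $v>1-\eta$ in $B_{2a}(x)$, so $\Lambda^-=0$ there. Let $\mathcal J$ be a set of at most two indices $j$ with $|X_j-x|\le a/2$. We have $\cL(\mu-v)\ge\sum_{j\in\mathcal J}\nu_j-2$ in $B_a(x)$, and we compare $\mu-v$ with the corresponding Dirichlet solution. After rescaling by $a$, we have $\mathcal A\to\mathrm{Id}$ uniformly, and each $\nu_j$ tends to the uniform probability measure on a sphere of radius $c$. By the De Giorgi--Nash estimate, the Dirichlet solutions converge uniformly to those of the Laplacian. Therefore
\begin{equation}\label{lieb}
\mu-v(y)\ge m\sum_{j\in\mathcal J}\Gamma\big(\max\{|y-X_j|,r\}\big)-C_0a^2\qquad\text{for }|y-x|\le a/2 .
\end{equation}
It is essential that $C_0$ does not depend on $c$.

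\begin{lemma}\label{exchange}
If $c$ is small, then $z_i\ge\mu-Ca^2$ for every $i$, and $X$ is an interior point of $\mathcal X$.
\end{lemma}
\begin{proof}
\emph{Step 1: a free site.} Let $v(x^*)=\mu$. Since $v\le\beta$, we have $d(x^*)>L_\ep$. By \eqref{lieb} with $x=y=x^*$, there is $c_1=c_1(N,p)\in(0,1/2)$ such that $\max\{|x^*-X_j|,r\}\ge c_1a$ for all $j$. We require $c<c_1/10$. Then $|x^*-X_j|\ge c_1a$, and $0\le\cL v\le2$ in $B_{c_1a/2}(x^*)$. Let $z_*$ denote the mean on $\partial B_r(x^*)$. Harnack's inequality gives $z_*(v)\ge\mu-C_0a^2$.

\emph{Step 2: moving one peak.} Fix $i$, and let $X'\in\mathcal X$ be obtained by replacing $X_i$ with $x^*$. Let $v'=v+\varphi$ be the minimizer for $X'$. The set $\cK$ does not depend on the configuration, so Lemma \ref{convex} gives
\[
0\ge\Phi(X',t)-\Phi(X,t)\ge\tfrac12Q(\varphi)-o(1)\|\varphi\|^2+\widehat I(X',v')-\widehat I(X,v').
\]
We estimate the last difference term by term. The maps $\pi$ for $X$ and $X'$ differ only on two balls of radius $2r$. Since $v'\in\cK^*$, the term $\Pi$ changes by at most $C\delta\gamma a^N=o(ma^2)$. The last term of $\widehat I$ changes by at least
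\[
2\tau m\,(\bar z(v')-1)\,(z_*-z_i)(v').
\]
For the terms $\cE$ we use Lemma \ref{local}(iii), the mean value theorem and \eqref{har}. We arrive at
\begin{equation}\label{ex}
\begin{split}
me_*\big[z_*(v)-z_i+z_*(\varphi)-z_i(\varphi)\big]&+\tfrac12Q(\varphi)-o(1)\|\varphi\|^2\\
&\le C_0c^Nm(\mu-z_i)^2+o(ma^2).
\end{split}
\end{equation}
Here $e_*=e'(\hat z)+o(1)\in[c_0,C_0]$, for some $\hat z$ between $z_i(v')$ and $z_*(v')$.

We have $|z_*(\varphi)|+|z_i(\varphi)|\le Ca^{1-N/2}\|\varphi\|$ and $0\le\mu-z_i\le2$. If $c$ is small, \eqref{ex} and Young's inequality yield
\[
\mu-z_i\le Ca^2,\qquad\|\varphi\|^2\le Cma^2 .
\]
In particular $e_*=1+o(1)$. Also $d(X_i)>L_\ep$, since otherwise $z_i\le1-2\ep+o(1)$.

\emph{Step 3: separation.} We now use \eqref{ex} with sharp constants. Consider the disjoint balls of radius $c_1a/3$ centred at $X_i$ and $x^*$. Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ vanishes outside these balls and $\varphi_2$ is harmonic in them. Since $\|\varphi_1\|_2\le C_0a\|\nabla\varphi_1\|_2$,
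\[
Q(\varphi)-o(1)\|\varphi\|^2\ge(1-o(1))\|\nabla\varphi_1\|_2^2+\tfrac12c_0\|\varphi_2\|^2 .
\]
The uniform probability measure on a sphere of radius $r$ has Newtonian energy $\Gamma(r)$. Hence
\[
z_i(\varphi_1)^2+z_*(\varphi_1)^2\le\Gamma(r)\|\nabla\varphi_1\|_2^2 .
\]
By the mean value property and the Sobolev inequality,
\[
|z_i(\varphi_2)|+|z_*(\varphi_2)|\le C_0a^{1-N/2}\|\varphi_2\| .
\]
Completing the squares in \eqref{ex}, we obtain
\[
\mu-z_i\le m\Gamma(r)+C_0a^2 .
\]
Suppose that $|X_i-X_j|=4r$ for some $j$. We take the mean of \eqref{lieb} on $\partial B_i$, with $x=X_i$ and $\mathcal J=\{i,j\}$, and get
\[
\mu-z_i\ge m\Gamma(r)+m\Gamma(4r)-C_0a^2 .
\]
Since $m\Gamma(4r)=\Gamma(4c)a^2$, this forces $\Gamma(4c)\le C_0$, which is false for small $c$.
\end{proof}

\begin{proposition}\label{inactive}
We have $\alpha<v<\beta$ in $\Omega_R$. In particular, $\Lambda^+=\Lambda^-=0$.
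\end{proposition}
\begin{proof}
By Lemma \ref{exchange} and \eqref{har}, there is $C_4$ such that $v\ge\mu-C_4a^2$ on all the spheres $\partial B_i$. Let $s\in[1-\eta,\mu]$ be the largest number such that $v\ge s\alpha_0(d)$. Since $v>0$, equality holds at some point $x_0$ where $\alpha_0(d)>0$.

Suppose that $s<\mu-C_4a^2$. Then a neighbourhood of $x_0$ meets neither the spheres nor $\{v=1+\eta\}$. There we have $\cL v\ge g(s\alpha_0(d))-C\delta$. By the strictness of the subsolution,
\[
\cL\big(v-s\alpha_0(d)\big)\ge\ep_1-C\delta>0\quad\text{near }x_0,
\]
which contradicts the strong maximum principle.

Thus $s\ge\mu-C_4a^2>1-\eta$, by Lemma \ref{balance}. This shows that $v>\alpha$ and $\Lambda^-=0$. If $\mu=1+\eta$, then $\bar z\ge1+\eta/2$ by Lemma \ref{exchange}, which contradicts \eqref{bal}. So $\mu<1+\eta$, and $v<\beta$ by Lemma \ref{EL}.
\end{proof}

\section{Existence of the solutions}\label{end}

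It remains to remove the terms that we added to $I$.

\begin{lemma}\label{stat}
Let $\xi$ be a smooth vector field with compact support in $\{\alpha_0(d)>0\}$, constant on each $B_i$. Put $T_s=\mathrm{id}+s\xi$ and $X^s=T_s(X)$. Then
\[
\frac d{ds}\Big|_{s=0}\widehat I(X^s,v\circ T_s^{-1})=0 .
\]
\end{lemma}
\begin{proof}
Here $\rho$ and $R$ are fixed. By Lemma \ref{exchange}, $X^s\in\mathcal X$ for small $|s|$. Let $v_s$ be the corresponding minimizer. As $s\to0$, we have $\widehat I(X^s,\cdot)\to\widehat I(X,\cdot)$ uniformly on bounded subsets of $\cK$. So $v_s\to v$ in $H^1$ by Lemma \ref{convex}, and uniformly by \eqref{LS}.

By Proposition \ref{inactive}, $\tilde v_s=v_s\circ T_s$ belongs to $\cK$ for small $|s|$. Therefore
\[
0\ge\Phi(X^s,t)-\Phi(X,t)\ge\widehat I(X^s,\tilde v_s\circ T_s^{-1})-\widehat I(X,\tilde v_s).
\]
The $s$-derivative of $\widehat I(X^s,\tilde v\circ T_s^{-1})$ is jointly continuous in $s$ and $\tilde v\in H^1$. We divide by $s$ and let $s\to0^\pm$.
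\end{proof}

\begin{proposition}\label{zero}
We have $Y=0$.
\end{proposition}
\begin{proof}
We apply Lemma \ref{stat} to $\xi=V\circ\pi$, where $V=\kappa*Y$. The means $z_i$ do not change along this variation. By \eqref{force},
\begin{equation}\label{key}
\int_{D_2}\Sigma:\nabla Y+\int_{D_2}\ell_\Sigma:\dot\Sigma=0,
\end{equation}
where $\dot\Sigma$ is the derivative of $\Sigma$ along the variation. Testing \eqref{Y} with $Y$, we see that the first integral equals $(\tau^{-1}+O(\gamma/\delta))\|\nabla Y\|_2^2$. We shall show that the second one is $o(1)\|\nabla Y\|_2^2$.

Let $V^\sharp(y)=\sup_{B_{2h}(y)}|\nabla V|$. It is bounded by a constant times the mean of $|\nabla Y|$ on $B_{3h}(y)$, so $\|V^\sharp\|_2\le C\|\nabla Y\|_2$. Let $\pi_s$ be the collapsing map of $X^s$. We substitute $T_s(x)$ for $x$ in the integral defining $\Sigma(y)$. On $B_{2r}(X_j)$ we have $|\xi-V(X_j)|\le2rV^\sharp(y)$, for the points $x$ which contribute. Consequently, at $s=0$,
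\begin{gather*}
\partial_s(\pi_s\circ T_s)=V(y)+O(hV^\sharp(y)),\\
|\partial_s(\nabla\pi_s\circ T_s)|+|\partial_s\nabla T_s|\le CV^\sharp(y).
\end{gather*}
The mean of $|\nabla v|^2+|v-1|$ on $B_{2h}(y)$ is at most $\gamma$. We conclude that
\begin{equation}\label{dot}
\dot\Sigma=-(V\cdot\nabla)\Sigma+O(\gamma V^\sharp),\qquad|\nabla\Sigma|\le C\gamma/h .
\end{equation}

The field $V$ itself may be large, and we handle the transport term by an inner variation of $Y$. Let $\widetilde V=\chi(d)V$, where $\chi=0$ for $d\le L+3\ep$ and $\chi=1$ for $d\ge L+4\ep$. Since $Y$ vanishes outside $D_2$, the Poincar\'e inequality in a strip of fixed width gives
\[
\|V-\widetilde V\|_n+\|\nabla\widetilde V\|_n\le C\|\nabla Y\|_n\qquad(n=2,3).
\]
We compare the maximizer $Y$ with $Y\circ(\mathrm{id}+s\widetilde V)^{-1}$, and find
\[
\int_{D_2}\ell_\Sigma:(\widetilde V\cdot\nabla)\Sigma=\int_{D_2}\big(\ell_\Xi:\nabla Y\nabla\widetilde V-\ell\dv\widetilde V\big).
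\]
By \eqref{ell}, the right hand side is bounded by $C(\gamma\|\nabla Y\|_2^2+\|\nabla Y\|_3^3)$. By \eqref{Y} and Proposition \ref{facts}(ii), this is at most $C\gamma\|\nabla Y\|_2^2$. Together with \eqref{dot} and $|\ell_\Sigma|\le C|\nabla Y|$, this yields
\[
\Big|\int_{D_2}\ell_\Sigma:\dot\Sigma\Big|\le C\frac\gamma h\|\nabla Y\|_2^2 .
\]
Since $\gamma/h\to0$, \eqref{key} implies $Y=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th}]
The conditions $A\ge A_0$ and $k\ge k_0A^{(N-2)/2}$ say that $\rho$ is small and $R$ is large, so all the previous results apply. Since $Y=0$, the first variation of $\Pi$ vanishes. Since also $\Lambda^\pm=0$, \eqref{bal} gives $\bar z=1$. Therefore $\partial_vI(X,v)=0$, and Lemma \ref{stat} holds with $I$ in place of $\widehat I$.

In particular $-\Delta v=g(v)$ in each $B_i$, so $v=w^0[v]$ there. Let $w$ be equal to $w[v]$ in each $B_i$, and to $v$ elsewhere. Then $I(X,v)=J(w)$, and the equation $\partial_vI=0$ becomes
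\[
-\Delta w=g(w)-t\rho^{-2}(w^-)^p+\sum_ib_i\cdot Z(\cdot-X_i)\quad\text{in }\Omega_R .
\]
Take a field $\xi$ equal to a constant vector $\xi_0$ on $B_i$ and supported in $B_{2r}(X_i)$. Lemma \ref{stat} gives
\[
0=J'(w)[\xi\cdot\nabla w]=\int b_i\cdot Z(x-X_i)\;\xi_0\cdot\nabla w\,dx .
\]
By Lemma \ref{local}, a suitable multiple of the matrix $\int Z(\cdot-X_i)\otimes\nabla w$ tends to the identity. Hence $b_i=0$, and $w$ solves \eqref{w}.

Outside the balls we have $w=v>0$. In each $B_i$, Lemma \ref{local} shows that $\{w\le0\}$ is a $C^1$ small perturbation of a closed ball of radius comparable to $\rho$. So $\{w<0\}$ has exactly $k$ components, and $\{w>0\}$ is connected. The function $u(x)=-w(Rx)$ solves \eqref{main} with $\lambda=tR^2$. The estimate of $\lambda$ follows from $t=1+o(1)$ and $|\Omega|R^N=kM(A-1)^{-(N-2)/2}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{fucik} and \ref{super}]
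We apply Theorem \ref{th} with $\vartheta=1/2$ and a fixed $A\ge A_0$. The values $\lambda$ obtained in this way tend to infinity with $k$. If $p=1$, then $(A\lambda,\lambda)\in\mathcal F(\Omega)$, and replacing $u$ with $-u$ gives the other ray. If $p>1$, then $\lambda^{1/(p-1)}u$ solves the equation of Theorem \ref{super} and has exactly $k+1$ nodal domains.
\end{proof}

\end{document}
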